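# Gaussian fluctuations of passage times on random quadrangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give i.i.d. lengths, bounded away from $0$ and $\infty$, to the edges of a uniform quadrangulation of the sphere with $N$ faces. The resulting first-passage distance is known to be asymptotic to a multiple of the graph distance, so that it converges to the Brownian map. We determine the next order. Between two typical vertices at graph distance $D$, the correction divided by $\sqrt D$ converges to a Gaussian variable. Over all pairs of vertices, the correction is at most $N^{1/8+o(1)}$. The proof traps almost geodesic paths near a few geodesics and uses this in a renormalization argument.

**Key words and phrases:** Brownian map; geodesics; random maps; first-passage percolation; central limit theorem.

## 1 Introduction

Large uniform quadrangulations of the sphere converge, after rescaling, to the Brownian map [LG13, Mi13]. Geodesics in this space are very rigid: two typical points are joined by a single geodesic, and geodesics toward a typical point merge [LG10, Mi09]. Bettinelli [Be16] extended this description to all compact orientable surfaces, by trapping arbitrary geodesics between typical ones.

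The Brownian map is expected to be insensitive to the microscopic definition of distances, and the basic test of this is first-passage percolation. Curien and Le Gall [CLG19] proved that, on a large triangulation, i.i.d. edge lengths multiply distances by a deterministic constant, up to an error of smaller order. Lehéricy [Le22] proved the same for quadrangulations and general maps. These laws of large numbers are the closest earlier results. They come from subadditivity and give no rate.

The next question, central in first-passage percolation, is the size and the law of the fluctuations. On $\mathbb Z^2$, one expects the exponent $1/3$ and a Tracy–Widom limit, and the classical general upper bound on the variance at distance $n$ is $n/\log n$ [BKS03]. We answer the question on random quadrangulations: the exponent is $1/2$ and the limit is Gaussian. No solvability or smallness of the disorder is needed. To our knowledge, no polynomial rate was previously available for general lengths on random maps.

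We cut the map into horizontal bands and rely on three facts.

(a) An almost geodesic path can cross a given level only in a few short intervals (Lemma 5).

(b) Such a path therefore follows one geodesic through many consecutive bands (Lemma 8).

(c) The time needed to cross a band hardly depends on the starting point, as long as this point stays near a given geodesic (Lemma 7).

If passage times are controlled at one scale, optimal paths are almost geodesic. By (b) and (c), their duration is then close to a sum of independent variables, which improves the control at a larger scale.

Fact (a) is a quantitative form of the argument of [Mi09, Be16], where uniqueness of geodesics is reduced to uniqueness of the minimum of a bridge. Our levels are a variant of the skeleton decomposition [Kr05, CM18]. The comparison with a half-planar model, and the idea of restarting a path at its optimal arrival point, come from [CLG19].

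## 2 Main results

Fix $K\ge1$ and a random variable $\omega\in[1,K]$. By scaling, this covers every law with compact support in $(0,\infty)$. Let $\mathfrak q_N$ be a uniform rooted quadrangulation of the sphere with $N$ faces, whose edges carry independent copies of $\omega$. The *length* of a path is its number of edges and its *time* is the sum of its weights. We write $d$ for the graph distance and $T$ for the least time between two vertices. By [Le22, Theorem 1], there is a constant $\mathbf c\in[1,K]$ such that
$$N^{-1/4}\max_{u,v}|T(u,v)-\mathbf c\,d(u,v)|\longrightarrow0\quad\text{in probability.}\tag{1}$$

**Theorem 1.** *Let $v_*$ be the root vertex of $\mathfrak q_N$ and let $v^\bullet$ be a uniform vertex. There is a constant $\sigma\ge0$, depending only on the law of $\omega$, such that*
$$\left(\frac{d(v_*,v^\bullet)}{N^{1/4}},\ \frac{T(v_*,v^\bullet)-\mathbf c\,d(v_*,v^\bullet)}{\sqrt{d(v_*,v^\bullet)}}\right)\xrightarrow[N\to\infty]{(d)}(D_\infty,\sigma\mathcal N).$$
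*Here $D_\infty$ is $(8/9)^{1/4}$ times the distance between two uniform points of the Brownian map, and $\mathcal N$ is an independent standard Gaussian variable. If $\omega$ has a bounded density, then $\sigma>0$.*

**Theorem 2.** *For all $\varepsilon>0$ and $A>0$,*
$$\mathbb P\Big(\max_{u,v\in V(\mathfrak q_N)}|T(u,v)-\mathbf c\,d(u,v)|>N^{1/8+\varepsilon}\Big)=O(N^{-A}).$$

Theorem 1 shows that the exponent $1/8$ is optimal when $\omega$ has a bounded density. We do not compute $\sigma$, and we treat only the sphere.

**Organization of the paper.** Section 3 describes the encoding, and Section 4 contains the geometric estimates. The renormalization step is carried out in Section 5 and yields Theorem 2. Section 6 proves the central limit theorem for maps conditioned on the distance between the two points. Section 7 contains the remaining proofs.

The letters $C,c$ denote positive constants that may change from line to line. We omit integer parts when they play no role.

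## 3 Encoding quadrangulations

### 3.1 Labeled trees

Under $\mathbb P$, let $\tau$ be a Galton–Watson tree with offspring law $(2^{-k-1})_{k\ge0}$, and let $|\tau|$ be its number of edges. Each vertex has a *depth*, which is the opposite of the usual label. The root $y$ has depth $0$, and the increments along edges are independent and uniform in $\{-1,0,1\}$. The *height* of $\tau$ is its maximal depth, and $\tau$ is *$r$-tall* if its height is at least $r$. Each corner carries an independent copy of $\omega$.

Draw an arc from each corner to the next corner, in cyclic contour order, whose depth is larger by one. If there is none, draw it to an extra vertex $x$ of depth $D:=\text{height}+1$. Each arc takes the weight of the corner it is issued from. By the Cori–Vauquelin–Schaeffer bijection (see [LGM12]), the arcs form a quadrangulation with $|\tau|$ faces, in which
$$d(v,x)=D-\operatorname{depth}(v).$$
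In particular $D=d(x,y)$. Under $\mathbb P_N:=\mathbb P(\cdot\mid|\tau|=N)$, the map is $\mathfrak q_N$, the vertex $x$ is uniform, and $y$ is an end of the root edge. We may thus replace $(v_*,v^\bullet)$ by $(y,x)$ in Theorem 1.

Let $\mu$ be the measure with density $2/k_y$ with respect to $\mathbb P$ on $\{|\tau|\ge1\}$, where $k_y$ is the number of children of $y$. It gives mass $12^{-N}/|\mathrm{Aut}|$ to each unrooted quadrangulation with $N$ faces and two distinct marked vertices $x,y$.

We use the following known facts.

**(F1)** We have $\mathbb P(|\tau|=N)\asymp N^{-3/2}$ and, by [BDG03],
$$h_r:=\mathbb P(\tau\text{ is }r\text{-tall})=\frac2{(r+1)(r+2)}.$$

**(F2)** The distance between two corners is at most $2$ plus twice the oscillation of the depth on a contour interval joining them. Under $\mathbb P_N$, rescale the depth along the contour by $2N$ in time and by $N^{1/4}$ in space. Each moment of the $\frac15$-Hölder norm of this process is bounded uniformly in $N$ [LGM12].

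**(F3)** Give weight $12^{-f}$ to a quadrangulation with $f$ inner faces and a general boundary of length $2p$, rooted on the boundary. The total weights $W_p$, with $W_0=1$, satisfy $\sum_pW_p8^{-p}=4/3$. If a vertex is marked, the distances to it along the boundary form, up to translation, a bridge with steps $\pm1$. Each of the $\binom{2p}p$ bridges has total weight $2^p$ [BG09].

**(F4)** The rescaled map $\mathfrak q_N$ converges to the Brownian map for the Gromov–Hausdorff–Prokhorov topology, and vertices at uniform contour times converge jointly to uniform points [LG13, Mi13]. Almost surely, the largest volume of a ball of radius $r$ in the limit is $o(r^2)$, and two uniform points are joined by a unique geodesic [LG10]. In particular, three uniform points are a.s. not aligned.

**(F5)** The maximal degree of $\mathfrak q_N$ is at most $\log^2N$ with probability tending to $1$. This follows from [GW00] and Tutte's bijection.

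### 3.2 Levels and trunks

For $t\ge1$, the *level* $V_t$ is the set of vertices of depth $t$ whose strict ancestors all have depth less than $t$. It is cyclically ordered by the contour. Its cardinality $Z_t$ is positive exactly when $t<D$.

Let $\tau_v$ be the tree of descendants of $v\in V_t$, with depths measured from $v$ and with the weights of its corners. Let $\mathcal F_t$ be generated by $\tau$ with these trees cut off at their roots, and by the weights of the remaining corners. Given $\mathcal F_t$, the trees $\tau_v$ are independent copies of $\tau$. This also holds under $\mu$, whose density is $\mathcal F_1$-measurable.

The arcs issued from corners of the $\tau_v$ form the *lower graph* at level $t$. The other arcs form the *upper graph*, which is $\mathcal F_t$-measurable. Since the depth varies by at most $1$ along the contour, these two graphs meet exactly in $V_t$. Thus $V_t$ separates $y$ from $x$.

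Following $r$ successive arcs from the first corner of $v\in V_t$ leads to a vertex $v^{\downarrow r}$, and we call this geodesic the *trunk* of $v$. If $t+r<D$, then
$$v^{\downarrow r}\text{ is the first vertex of }V_{t+r}\text{ in the first }r\text{-tall tree at or after }\tau_v.\tag{2}$$

The *line model* is the graph obtained by the same construction from i.i.d. trees indexed by $V_0=\mathbb Z$. There, $Y_r(v)\in[r,Kr]$ denotes the least time of a path from $v\in\mathbb Z$ to $V_r$. An optimal path has length at most $Kr$.

## 4 Geometric estimates

The first lemma transfers estimates from finite maps to the line model.

**Lemma 3.** *Let $\mathcal A$ be a property of $W$ consecutive trees. Let $\mathcal B$ be an event that occurs whenever $W$ consecutive trees of some level satisfy $\mathcal A$. Then $\mathbb P^{\otimes W}(\mathcal A)\le CW\,\mathbb P(\mathcal B)$.*

*Proof.* Let $r=\lceil2\sqrt W\rceil$. From a level with $Z_t<W$, the process $Z$ dies out within $r$ generations with probability at least $1-Wh_r\ge1/2$. Hence
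$$\mathbb P\Big(D>kr,\ \sup_tZ_t<W\Big)\le2^{1-k}h_r,$$
which is less than $h_{kr}/2$ for a large constant $k$. So $\mathbb P(\sup_tZ_t\ge W)\ge c/W$. At the first level with $Z_t\ge W$, the first $W$ trees are i.i.d. ∎

An *$r$-wall* is a sequence of consecutive trees $\tau_i,\dots,\tau_j$, with $i<j$, having two properties:

- $\tau_i$ and $\tau_j$ are $r$-tall;
- no path inside these trees joins $\tau_i$ to $\tau_j$ with length at most $r$ and all depths at most $r$.

An arc ending at depth at most $r$ cannot jump over an $r$-tall tree. Therefore, *a path of length at most $r$ in the lower graph, started at a root between two $r$-walls, stays in the trees spanned by these walls.*

**Lemma 4.** *There is a constant $b$ such that, for all $r\ge1$, $br^2$ independent trees contain an $r$-wall with probability at least $1/2$.*

*Proof.* It suffices to treat large $r$, since a wall for one value of $r$ is a wall for all smaller values. By (F1) and the symmetry of depths, a tree has at least $r^4$ vertices and depth oscillation at most $C_1r$ with probability at least $cr^{-2}$, if $C_1$ is large. Call such a tree *good*.

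Take $\eta$ small, then $b$ large. With probability at least $3/4$, the following all hold: the first and last thirds of the trees contain $r$-tall trees $\tau_i$ and $\tau_j$; the middle third contains $cb$ good trees; the total size is at least $\eta b^2r^4$.

Suppose in addition that a path as in the definition joins $\tau_i$ to $\tau_j$. For each root $u$ in the middle third, it uses an arc from a tree before $\tau_u$ to a tree at or after $\tau_u$. This arc ends at $u^{\downarrow k}$ for some $k\le r$. All these roots are thus within distance $2r$ of the start of the path. By (F2), a map containing these trees satisfies
$$\mathcal B:\quad |\tau|\ge\eta b^2r^4\ \text{ and some ball of radius }Cr\text{ has at least }cbr^4\text{ vertices.}$$

Sizes above $b^2r^4/\eta$ contribute at most $C\sqrt\eta$ to $br^2\,\mathbb P(\mathcal B)$. For the other sizes, the ball has rescaled radius of order $b^{-1/2}$ and rescaled volume of order $b^{-1}$. By (F4), their contribution vanishes as $r\to\infty$ and then $b\to\infty$. By Lemma 3, the additional supposition has probability at most $1/4$. ∎

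We now prove Fact (a). For $E\ge1$, let $A_t(E)$ be the set of $v\in V_t$ at distance at most $t+E$ from $y$ *in the upper graph*. This set is $\mathcal F_t$-measurable.

**Lemma 5.** *For all integers $E,X\ge1$,*
$$\sum_{t\ge1}\mu\big(t<D,\ A_t(E)\text{ is not covered by }X\text{ intervals of }V_t\text{ with at most }E^2\text{ vertices each}\big)\le CE^{-1}e^{-cX}.$$

*Proof.* Cut the tree at level $t$, and suppose that it then has $k$ edges and $Z_t=p$. This cut tree has probability $\frac1212^{-k}2^p$. Its own quadrangulation is the upper graph $U$ together with one vertex joined once to each element of $V_t$. So $U$ is a quadrangulation with $f=k-p$ inner faces and a boundary of length $2p$, on which every second corner is a different vertex of $V_t$.

The triple $(U,y,V_t)$ determines $t$. Summing over the $k_y$ possible root arcs, its $\mu$-mass is $12^{-f}6^{-p}/|\mathrm{Aut}|$.

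At the boundary corner of each $v\in V_t$, attach an independent quadrangulation with a boundary. Choose it with probability $\frac34 12^{-f'}8^{-p'}$ if it has $f'$ faces and perimeter $2p'$. By (F3), this is a probability law. The operation is injective: we recover $U$ by cutting at all boundary vertices with the parity of $V_t$ and keeping the part containing $y$. It does not change distances in $U$.

Since $6^{-p}(3/4)^p=8^{-p}$, the resulting map, with $f$ faces and perimeter $2p$ in total, has mass $12^{-f}8^{-p}/|\mathrm{Aut}|$. By (F3), the image measure is dominated by the following one. The half-perimeter $p$ has mass
$$\frac1p\binom{2p}p4^{-p}\le p^{-3/2},$$
and the distances from $y$ along the boundary form a uniform bridge. These distances are at least $t-1$. So $A_t(E)$ lies in the set $S$ of times at which the bridge is within $E+1$ of its minimum.

Each half of the bridge has bounded density with respect to simple random walk. Divide the halves into segments of $E^2$ steps. If $S$ meets more than $X$ segments, it meets more than $X/2$ in one half. Let $z$ be the minimum on the first of these. Afterwards, the walk never goes below $z-E-1$, although it is at most $z+E+1$ in at least $X/2-1$ segments. From such a value, it goes below $z-E-1$ within $9E^2$ steps with probability at least $c$. A union bound over the first segment bounds the probability by $C(p/E^2)e^{-cX}$.

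One interval suffices when $p\le E^2$. It remains to sum $p^{-3/2}\min\{1,C(p/E^2)e^{-cX}\}$ over $p>E^2$. ∎

The last lemma passes from typical pairs of vertices to all pairs.

**Lemma 6.** *Let $\mathcal P$ be a set of pairs of distinct vertices, defined in terms of the unrooted weighted map. For $L\ge10$ and $\zeta\in(0,1)$,*
$$\mathbb P\big(\exists u,v:\ B(u,L)\times B(v,L)\subseteq\mathcal P\big)\le C\zeta^{-2}\mu\big((x,y)\in\mathcal P\big)+CL^{-2}\zeta^{2/5}.$$

*Proof.* A contour interval of $k$ steps visits at least $k/2$ vertices. By (F2), every ball of radius $L$ contains a proportion $\zeta$ of the vertices, unless the Hölder norm exceeds $cLN^{-1/4}\zeta^{-1/5}$. By (F1) and the fourth moment bound, this exception has probability at most
$$C\sum_NN^{-3/2}\min\{1,N\zeta^{4/5}L^{-4}\}\le CL^{-2}\zeta^{2/5}.$$
Otherwise, a proportion $\zeta^2$ of the pairs belongs to $\mathcal P$. Finally, an unmarked map has comparable masses under $\mathbb P$ and $\mu$. ∎

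## 5 Renormalization

### 5.1 Setting

For $\gamma\in[1,K]$, set
$$\Phi_r(\gamma):=\max_{d(u,v)\le r}|T(u,v)-\gamma\,d(u,v)|.$$
Cutting a graph geodesic, or a time-optimal path, into pieces whose ends are at distance $r$ gives, for all $u,v$,
$$|T(u,v)-\gamma\,d(u,v)|\le\big(1+d(u,v)/r\big)\Phi_r(\gamma).\tag{3}$$
By stopping an optimal path, the lower bound in (3) remains true if $d(u,v)$ is replaced throughout by any smaller integer.

Fix $\theta=10^{-4}$, $\delta\in(0,10^{-6}]$ and $\chi\in[\frac1{20},\frac23]$. Let $L\ge10$ be a unit of length and set $\varphi(r):=L(r/L)^\chi$. **No constant in Sections 5.1–5.4 depends on $L$.** Consider the property
$$(\mathrm A_r)\qquad\text{there is }c_r\in[1,K]\text{ such that }\ \mathbb P\big(\Phi_r(c_r)>\varphi(r)\big)\le L^{-2}(r/L)^{-10}.$$

Let $\ell$ be an integer such that $\Lambda:=\ell/L$ is large, and let $M$ be an integer in $[\Lambda^\theta/4,4\Lambda^\theta]$. We write $\varphi=\varphi(\ell)$ and
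$$X=M^\delta,\quad E=M^3\varphi,\quad s=4E,\quad\rho=M^2s,\quad m=X\rho^2,\quad W=4X\ell^2+1,\quad r_0=\ell\Lambda^{-1/6}.$$
Note that $m\le M^{11}\varphi^2$, that $\varphi\le\ell\Lambda^{-1/3}$, and that $L\le\rho\le r_0$. We assume $(\mathrm A_\ell)$ and $(\mathrm A_{r_0})$, and we put
$$a:=\mathbb E\,Y_\ell(0),\qquad\bar c_\ell:=a/\ell,\qquad\sigma_\ell^2:=\operatorname{Var}(Y_\ell(0))/\ell.$$

An event is *negligible* if, for every $B$, its measure is at most $L^{-2}\Lambda^{-B}$ once $\Lambda$ exceeds a threshold depending on $B$. Since $\mu(D>\ell)\le4L^{-2}$, an event contained in $\{D>\ell\}$ with conditional probability at most $Ce^{-cX}$ given $\mathcal F_\ell$ is negligible. So is a union of $\Lambda^{O(1)}$ such events.

### 5.2 Crossing one band

The next lemma contains Fact (c).

**Lemma 7.** *In the line model, let $Y^-:=\min_{|v|\le m}Y_\ell(v)$.*

(i) *We have $|a-c_\ell\ell|\le C_0\varphi$. With probability at least $1-\Lambda^{-6}$, we have $|Y_\ell(v)-a|\le C_0\varphi$ for all $|v|\le m$. In particular, $\sigma_\ell\sqrt\ell\le C\varphi$.*

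(ii) *We have $\mathbb E[Y_\ell(0)-Y^-]\le\varphi/M$.*

*Proof.* Consider the $W$ trees centered at $0$. By Lemma 4, except with probability $Ce^{-cX}$, they contain a $2K\ell$-wall on each side of $[-m,m]$. All paths of length at most $2K\ell$ from $[-m,m]$ then stay in these trees. For $r\in\{r_0,\ell\}$, consider the following properties.

- (α) In such a path, each portion whose ends differ in depth by $r$ takes time at least $c_rr-\varphi(r)$.
- (β) Each $v\in[-m,m]$ is joined to $v^{\downarrow r}$ inside these trees in time at most $c_rr+C\varphi(r)$.

Suppose that the trees contain the walls and are consecutive trees of a level of a map with $\Phi_r(c_r)\le\varphi(r)$. Then (α) is immediate.

For (β), let $k=3\varphi(r)$, and take an optimal path in that map from $v^{\downarrow k}$ to $v^{\downarrow r}$. Its time is at most $c_r(r-k)+\varphi(r)$. If it touched the level of $v$, its time would be at least $c_r(r+k)-2\varphi(r)$, which is larger. So it stays in the lower graph. Preceded by the trunk from $v$ to $v^{\downarrow k}$, it has length at most $Kr$ and stays between the walls. This gives (β).

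By Lemma 3, the walls exist and (α), (β) hold except with probability
$$CWL^{-2}(r_0/L)^{-10}+Ce^{-cX}\le\Lambda^{-6}.$$
Taking $r=\ell$ proves (i).

For (ii), let $Y'$ be the least time from $0^{\downarrow r_0}$ to $V_{r_0+\ell}$ in the lower graph at level $r_0$. It has the same law as each $Y_\ell(v)$. Except with probability $Cm/r_0^2$, no tree in $[-m,m]$ is $r_0$-tall, so that all the $v^{\downarrow r_0}$ coincide. Then (α) and (β), with $r=r_0$, give
$$Y_\ell(v)+c_{r_0}r_0-\varphi(r_0)\le Y_{\ell+r_0}(v)\le c_{r_0}r_0+C\varphi(r_0)+Y'.$$
Using (i) when this argument does not apply, we obtain
$$\mathbb E\big[(Y_\ell(v)-Y')_+\big]\le C\varphi(r_0)+C\varphi\,m/r_0^2+C\ell\Lambda^{-6}\le M^{-35}\varphi.$$
The last inequality uses $\varphi(r_0)\le\Lambda^{-1/120}\varphi$ and $m/r_0^2\le M^{11}\Lambda^{-1/3}$. The two variables have the same mean, so $\mathbb E|Y_\ell(v)-Y'|\le2M^{-35}\varphi$.

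Set $J=\varphi/M^2$, and cut $[-m,m]$ into cells of length $M^{-17}J^2$. There are at most $CM^{32}$ cells. The probability that some cell contains two $J$-tall trees is at most $CM^{32}M^{-34}$. If none does, (2) shows that each $v$ is within distance $2J$ of an endpoint $v'$ of its cell. Then $Y_\ell(v)\ge Y_\ell(v')-2KJ$. Summing over endpoints and using (i) again,
$$\mathbb E[Y'-Y^-]\le CM^{32}M^{-35}\varphi+2KJ+CM^{-2}\varphi+C\ell\Lambda^{-6}\le\varphi/M.\qquad∎$$

### 5.3 Trapping almost geodesic paths

The levels $t_j:=j\ell$ are called *junctions*. A path from $y$ to $x$ is *short* if its length is at most $D+E$. Given vertices $a_j\in V_{t_j}$ on such a path, an index $j\ge2$ with $t_{j+2}<D$ is a *switch* if
$$a_j^{\downarrow(\ell+\rho)}\ne a_{j+1}^{\downarrow\rho}.$$

**Lemma 8.** *Outside a $\mu$-negligible event, if $D\le2M\ell$, then every short path has at most $X$ switches, for every choice of the $a_j$.*

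*Proof.* Fix an *offset* $o\in\mathbb Z/s\mathbb Z$, and consider the levels $t\equiv o$ with $\ell<t\le2M\ell$.

At such a level, choose in an $\mathcal F_t$-measurable way a cover of $A_t(E)$ as in Lemma 5, if there is one. Extend each of its intervals by $Xs^2$ vertices on both sides, or to the whole level if there is no room. Call $t$ *defective* if there is no cover, or if some extension other than the whole level lacks a $2s$-wall on one side.

For $t\in(t_{i-1},t_i]$, call $t$ *dangerous* if an extended interval contains a tree that is $\max(t_i-t,\rho)$-tall. The band $(t_{i-1},t_i]$ is *safe* if it contains no dangerous level.

By Lemmas 4 and 5, the $\mu$-measure of the existence of a defective level, averaged over $o$, is negligible. The extended intervals contain at most $3X^2s^2$ vertices. Hence, given $\mathcal F_{t_{i-1}}$, the $i$-th band is unsafe with probability at most
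$$CX^2s^2\sum_t\max(t_i-t,\rho)^{-2}\le CX^2s/\rho=CX^2M^{-2}.\tag{4}$$
This event is $\mathcal F_{t_{i+1}}$-measurable. Treating even and odd $i$ separately, we see that the event of having more than $X/2$ unsafe bands is negligible. By Markov's inequality, outside a negligible event, at least half of the offsets have no defective level and at most $X/2$ unsafe bands.

Now take a short path. It has at most $E/2$ steps decreasing the depth, so at most $E$ depths are visited more than once. As $s=4E$, we may choose one of the preceding offsets so that each depth $t\equiv o$ is visited only once. The vertex $g_t$ visited at that depth belongs to $V_t$, since $V_t$ separates $y$ from $x$. The path lies in the upper graph before $g_t$ and in the lower graph after it. In particular $g_t\in A_t(E)$.

The portion from $g_t$ to $g_{t+s}$ has length at most $2s$. It is therefore trapped in the trees of one extended interval. Suppose that $t\in(t_{i-1},t_i]$ is not dangerous. By (2), all the vertices of levels $t,\dots,t+s$ in these trees have the same trunk from level $t_i+\rho$ on.

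The vertex $a_j$ lies on one of these portions, with $t\le t_j<t+s$. Chaining the preceding observation, $j$ is not a switch when bands $j$ and $j+1$ are both safe. ∎

### 5.4 The renormalization step

**Proposition 9.** *Outside a $\mathbb P$-negligible event,*
$$\Phi_{M\ell}(\bar c_\ell)\le X^4\big(\sigma_\ell\sqrt{M\ell}+\varphi+\Phi_\ell(\bar c_\ell)\big).$$

*Proof.* Write $\Psi=\Phi_\ell(\bar c_\ell)$ and $\Theta=\sigma_\ell\sqrt{M\ell}+\varphi$. We first show that, outside a $\mu$-negligible event,
$$D\le2M\ell\quad\Longrightarrow\quad|T(x,y)-\bar c_\ell D|\le X^3(\Theta+\Psi).\tag{5}$$
By (3), we may assume $D>4\ell$. We discard negligible events as we go.

**Step 1. Regular junctions.** On $\{D\le2M\ell\}$, no tree of any level is $2M\ell$-tall. So we may assume that $Z_{t_j}\le XM^2\ell^2$ for all $j$. By (F1) and union bounds, we may also assume that, at each junction:

- at most $M^3$ trees are $\ell$-tall;
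- any $m$ consecutive trees include a $\rho$-tall one.

From a level with $Z_t\le z$, extinction occurs within $2\sqrt z$ generations with probability at least $1/2$. So, for each $z\ge\ell^2$, outside a negligible event,
$$\#\{j:\ 1\le Z_{t_j}\le z\}\le CX\sqrt z/\ell.\tag{6}$$

For $v\in V_{t_j}$, let $Y(v)$ be the least time from $v$ to $V_{t_{j+1}}$ in the lower graph at level $t_j$. Let $Y^-(v)$ be the minimum of $Y$ over the vertices within $m$ positions of $v$. These variables are $\mathcal F_{t_{j+1}}$-measurable. Suppose that $Z_{t_j}\ge W$. Thanks to the walls, the values of $Y$ within $m$ positions of a given vertex have, given $\mathcal F_{t_j}$, the same law as in the line model, up to $Ce^{-cX}$ in total variation.

Call $j$ *regular* if $Z_{t_j}\ge W$ and $|Y(v)-a|\le C_0\varphi$ for all $v\in V_{t_j}$. If $W\le Z_{t_j}\le XM^2\ell^2$, Lemma 7(i) and a union bound show that $j$ is irregular with conditional probability at most $1/M$. Together with (6), this lets us assume that there are at most $X^2$ irregular junctions.

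**Step 2. Sums along adapted sequences.** Let $\xi_j(v)$ and $\xi_j^-(v)$ be the projections of $Y(v)$ and $Y^-(v)$ onto $[a-C_0\varphi,a+C_0\varphi]$. Set both equal to $a$ if $Z_{t_j}<W$.

Let $z_j\in V_{t_j}$ be $\mathcal F_{t_j}$-measurable. By Lemma 7, $\xi_j(z_j)$ and $\xi_j^-(z_j)$ have conditional means within $2\varphi/M$ of $a$. Their conditional variances are at most $2\ell\sigma_\ell^2+C\varphi^2/M$. By Bernstein's inequality for martingales, except with conditional probability $Ce^{-cX}$,
$$\text{all partial sums of at most }2M\text{ terms of }\big(\xi_j(z_j)-a\big)\text{ or }\big(\xi_j^-(z_j)-a\big)\text{ are bounded by }X\Theta.\tag{7}$$

**Step 3. Upper bound.** Let $z_1\in V_{t_1}$ lie on the trunk of $y$. If $Z_{t_j}\ge W$ and $|Y(z_j)-a|\le C_0\varphi$, let $z_{j+1}$ be the end of a path achieving $Y(z_j)$. Otherwise let $z_{j+1}=z_j^{\downarrow\ell}$. Then
$$T(z_j,z_{j+1})\le\xi_j(z_j)+(C_0\varphi+\Psi)\mathbf 1_{\{j\text{ irregular}\}}.$$
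We sum, using (7), and use (3) for the two end portions. This gives the upper bound in (5).

**Step 4. Lower bound.** Let $a_j$ be the last visit to $V_{t_j}$ of a time-optimal path from $y$ to $x$. These vertices are visited in order, and
$$T(a_j,a_{j+1})\ge\max\{Y(a_j),\,a-\Psi\}.\tag{8}$$
The two end portions are again handled by (3).

Suppose first that $\Psi>M\varphi$. Then (8) and Step 1 give
$$T(x,y)\ge\bar c_\ell D-2MC_0\varphi-(X^2+C)\Psi,$$
which implies the lower bound in (5).

Suppose now that $\Psi\le M\varphi$. Join $y,a_1,a_2,\dots,x$ by graph geodesics. The total length is at most $T(x,y)\le2KM\ell$. Applying (3) to each piece and to $(x,y)$, this length is at most $D+CM\Psi\le D+E$. The path is therefore short, and by Lemma 8 it has at most $X$ switches.

Consider a maximal run of indices without a switch, starting at $i$, and set $z_j=a_i^{\downarrow(j-i)\ell}$ for $j>i$. By induction, $z_j^{\downarrow\rho}=a_j^{\downarrow\rho}$ along the run. By (2) and Step 1, $a_j$ is within $m$ positions of $z_j$. For regular $j$, (8) thus gives
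$$T(a_j,a_{j+1})\ge\xi_j^-(z_j).$$

The vertex $a_i$ is not adapted. However, $z_{i+1}$ belongs to the $\mathcal F_{t_{i+1}}$-measurable set $\{v^{\downarrow\ell}:v\in V_{t_i}\}$, which has at most $M^3$ elements. We may assume (7) for all the trunks starting from these sets, for all $i$. Each run then loses at most $X\Theta$. Each switch, irregular junction or first index of a run loses at most $C(\varphi+\Psi)$. This proves (5).

**Step 5. All pairs.** The variable $\Psi$ does not depend on $x$ and $y$. Suppose that a pair $(u,v)$ violates the bound of the proposition. By (3), $d(u,v)>4\ell$. Moving $u$ and $v$ by at most $L$ changes $T-\bar c_\ell d$ by at most $4KL\le C\varphi$. So every pair in $B(u,L)\times B(v,L)$ violates (5). We conclude by Lemma 6, taking for $\zeta$ an arbitrarily large negative power of $\Lambda$. ∎

### 5.5 Proof of Theorem 2

We say that an event holds *with overwhelming probability* (w.o.p.) if its complement has probability smaller than any power of the scale parameter. Consider the property
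$$(\mathrm H_\chi)\qquad\Phi_r(\mathbf c)\le r^\chi\ \text{ w.o.p. under }\mathbb P,\text{ as }r\to\infty.$$

**Remark.** Let $\chi<1$ and $A\ge10$. Suppose that $\mathbb P(\Phi_r(c_r)>Cr^\chi)=O(r^{-A})$ for some constants $c_r$. Then the same holds with $c_r=\mathbf c$ and a larger $C$.

Indeed, $\mathbb P(D\ge r)\asymp r^{-2}$. For $r\le r'\le2r$, some weighted map thus satisfies the bounds at both scales and has a pair of vertices at distance $r$. This gives $|c_r-c_{r'}|\le Cr^{\chi-1}$. So $c_r$ converges at rate $r^{\chi-1}$, and its limit is $\mathbf c$ by (1).

**Proposition 10.** *Property $(\mathrm H_\chi)$ holds for every $\chi>1/2$.*

*Proof.* Take $\chi=\frac12+5\delta$, $A\ge10$ and $p=3A+3$. We show that, for $L$ large and every integer $r\ge L$, there is $c_r\in[1,K]$ with
$$\mathbb P\big(\Phi_r(c_r)>u\,\varphi(r)\big)\le L^{-2}(r/L)^{-A}u^{-p}\qquad\text{for all }u\ge1.\tag{9}$$
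Since $\Phi_r\le Kr$, only the values $u\le Kr/L$ matter.

By (F2), we have $\mathbb P_N(\max|T-\mathbf cd|>L)\le\min\{1,CN/L^4\}$. With (1), (F1) and dominated convergence, this gives
$$\mathbb P(\max|T-\mathbf cd|>L)=o(L^{-2}).$$
So, given any $\Lambda_0$, we can choose $L$ such that (9) holds for $L\le r\le\Lambda_0L$, with $c_r=\mathbf c$.

Let $r>\Lambda_0L$, and assume (9) at all smaller scales. Set $\ell=\lfloor L(r/L)^{1/(1+\theta)}\rfloor$, $M=\lceil r/\ell\rceil$ and $c_r=\bar c_\ell$. By Proposition 9 and Lemma 7(i), outside a negligible event,
$$\Phi_r(c_r)\le M^{4\delta}\big(C\sqrt M\,\varphi(\ell)+\Phi_\ell(c_\ell)\big)\le\tfrac12\varphi(r)+M^{4\delta}\Phi_\ell(c_\ell).$$
There, $\Phi_r(c_r)>u\varphi(r)$ forces $\Phi_\ell(c_\ell)>M^{1/3}u\varphi(\ell)$. By induction, this has probability at most
$$L^{-2}\Lambda^{-A}M^{-A-1}u^{-p}\le\tfrac12L^{-2}(r/L)^{-A}u^{-p}.$$
The negligible event obeys the same bound for $u\le Kr/L$, provided that $\Lambda_0$ is large. This choice of $\Lambda_0$ does not depend on $L$, so (9) is proved.

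As $A$ and $\delta$ are arbitrary, the Remark concludes the proof. ∎

By (F2), the diameter of $\mathfrak q_N$ is at most $N^{1/4+\varepsilon}$ w.o.p. Conditioning on $|\tau|=N$ costs only a factor $CN^{3/2}$. Theorem 2 thus follows from Proposition 10 with $r=N^{1/4+\varepsilon}$. ∎

## 6 The central limit theorem at a given distance

For $\beta\ge0$, let $\mathbb Q$ be the law $\mathbb P(\cdot\mid D=n)$ reweighted by $e^{-\beta|\tau|/n^4}$. We consider values of $n$ for which the normalizing constant stays bounded away from $0$, so that $\mathbb Q\le C\,\mathbb P(\cdot\mid D=n)$.

We assume $(\mathrm H_\chi)$ for some $\chi\in[\frac1{20},\frac23]$, and we use Section 5 with $L=10$ and $\delta=10^{-6}$. Let
$$n^{1/(1+\theta)}\le\ell\le3n^{1/(1+\theta)},\qquad M=\lceil n/\ell\rceil,\qquad\nu=1/50,\qquad\kappa=\nu/10.$$
We have $\mathbb P(D=n)\asymp n^{-3}$, and $k_y$ has a geometric tail. So the events found negligible in Section 5 are avoided w.o.p. under $\mathbb Q$. Moreover, $\Psi\le C\varphi$ w.o.p.

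**Proposition 11.** *Let $G$ be the distribution function of $\sigma_\ell\sqrt n\,\mathcal N$, and let $\Delta=CM^\nu\varphi$. For all real $u$,*
$$G(u-\Delta)-CM^{-\kappa}\le\mathbb Q\big(T(x,y)-\bar c_\ell n\le u\big)\le G(u+\Delta)+CM^{-\kappa}.$$

*Proof.* Set $n_1=M^{\nu/2}\ell$ and $z_*=M^{\nu/2}\ell^2$, and
$$j_0=\lceil M^{\nu/2}\rceil+1,\qquad j_1=j_0+\lceil M^\nu\rceil,\qquad j_2=M-\lceil M^\nu\rceil.$$

**Step 1. Levels are large.** Let $S$ be the first $t\ge n_1$ with $1\le Z_t\le z_*$. By (F1), $\mathbb P(S<\infty)\le2n_1^{-2}$ and, on $\{S\le n-n_1\}$,
$$\mathbb P(D=n\mid\mathcal F_S)\le Cz_*(n-S)^{-3}.$$
After $S$, extinction occurs within $2\sqrt{z_*}\le n_1$ generations with probability at least $1/2$. So, for $n_1\le k\le n/4$,
$$\mathbb P(n-2k\le S\le n-k)\le2\,\mathbb P(n-2k<D\le n)\le Ck/n^3.$$
Summing over dyadic $k$ gives $\mathbb Q(S\le n-n_1)\le Cz_*/n_1^2=CM^{-\nu/2}$.

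**Step 2. Trunks merge at the start.** Let $t=t_{j_0}$ and $r=t_{j_1}-t$. The generating function $f$ of $Z_t$ is convex and satisfies $f(1-h_r)=1-h_{t+r}$. The probability that $D=n$ and that exactly one tree of level $t$ is $r$-tall equals
$$f'(1-h_r)\,(h_{n-1-t}-h_{n-t})\ge\frac{h_{t+r-1}-h_{t+r}}{h_{r-1}-h_r}\,\mathbb P(D=n)\ge(1-Ct/r)\,\mathbb P(D=n).$$
By (2), except with $\mathbb Q$-probability $CM^{-\nu/2}$, all trunks from $V_{t_{j_0}}$ have merged with the trunk of $y$ by level $t_{j_1}$.

**Step 3. The trees under $\mathbb Q$.** Given $\mathcal F_t$, the trees of level $t$ are i.i.d. with a tilted law, conditioned on their maximal height being $n-1-t$. The tilted law is within $Cn^{-2}$ of $\mathbb P$ in total variation, and has density at most $2$.

Fix an $\mathcal F_t$-measurable set of $k$ trees. By exchangeability, the maximal height is attained outside this set with probability at least $1-k/Z_t$. Given such outside trees, the $k$ trees are independent, each conditioned only on having height at most $n-1-t$. This has two consequences.

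First, a given tree is $r$-tall with conditional probability at most $1/Z_t+Cr^{-2}$. Repeat (4) for a fixed offset. The probability of a dangerous level $t\in[n_1,n-n_1]$ with $Z_t\ge z_*$ is at most
$$CX^2\big(M^{-1}+ns/z_*\big)\le M^{-1/2}.$$
Use Step 1, Markov's inequality over offsets, and the proof of Lemma 8. Except with probability $CM^{-\kappa}$, no short path has a switch between $j_0$ and $j_2$.

Second, the $W$ trees around an $\mathcal F_{t_j}$-measurable vertex $z_j$ have a conditional law within total variation distance
$$CW\big(Z_{t_j}^{-1}+(n-t_j)^{-2}\big)$$
of $\mathbb P^{\otimes W}$. By Step 1 and (6), applied to dyadic values of $z$, the sum of these errors over $j_1\le j<j_2$ is at most $CX^2M^{-\nu/4}\le M^{-\kappa}$, except with probability $CM^{-\kappa}$.

Therefore, for any adapted sequence $(z_j)$, the pairs $(Y(z_j),Y^-(z_j))$, $j_1\le j<j_2$, can be coupled with independent copies of $(Y_\ell(0),Y^-)$. The coupling fails with probability at most $CM^{-\kappa}$.

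**Step 4. Conclusion.** The portions before $t_{j_1}$ and after $t_{j_2}$ each span $O(M^\nu\ell)$ levels. By (3), they contribute an error $O(M^\nu\varphi)$.

Start on the trunk of $y$ at level $t_{j_1}$ and restart each time at the optimal arrival point. This defines an adapted sequence $(z_j)$, and
$$T(x,y)-\bar c_\ell n\le\sum_{j_1\le j<j_2}(Y(z_j)-a)+CM^\nu\varphi.$$

For the other direction, let $z'_j$ be the vertex of the trunk of $y$ in $V_{t_j}$. By Steps 2 and 3 above, and Step 4 of Proposition 9, except with probability $CM^{-\kappa}$,
$$T(x,y)-\bar c_\ell n\ge\sum_{j_1\le j<j_2}(Y^-(z'_j)-a)-CM^\nu\varphi.$$
By Lemma 7(ii) and Markov's inequality, replacing $Y^-$ by $Y$ in this sum costs at most $M^\nu\varphi$, except with probability $CM^{-\nu}$.

Both bounds now involve a sum of $n/\ell-O(M^\nu)$ independent copies of $Y_\ell(0)-a$. These are bounded by $C_0\varphi$ except with probability $\Lambda^{-6}$ each. After this truncation, the $L^1$ Berry–Esseen bound [Go07] puts the sum within Wasserstein distance $C\varphi$ of $\sigma_\ell\sqrt n\,\mathcal N$. Markov's inequality finishes the proof. ∎

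Take $\beta=0$ and $n=\lfloor\ell^{1+\theta}\rfloor$, and apply Proposition 11 with $\ell$ and with $\ell'\in[\ell,2\ell]$. Both applications describe the same distribution. Comparing its median and its upper quartile gives
$$\sqrt n\,|\bar c_\ell-\bar c_{\ell'}|+|\sigma_\ell-\sigma_{\ell'}|\le CM^{-\kappa}(\sigma_\ell+\sigma_{\ell'})+CM^{\nu-1/2}\ell^{\chi-1/2}.\tag{10}$$

Choose $\chi=\frac12+\theta/10$, as allowed by Proposition 10. Then $M^{-\kappa}$ and the last term of (10) are negative powers of $\ell$. Summing over dyadic scales shows that $\sigma_\ell$ is bounded and converges to some $\sigma\ge0$. It also shows that $\sqrt n\,|\bar c_\ell-\mathbf c|\to0$, since $\bar c_\ell\to\mathbf c$ by Lemma 7(i).

Set $\Gamma=(T(x,y)-\mathbf cD)/\sqrt D$. Proposition 11 now gives $\Gamma\to\sigma\mathcal N$ in law under $\mathbb Q$. Consequently, for $f$ bounded and continuous, with $\bar f=\mathbb Ef(\sigma\mathcal N)$, and for every $\beta\ge0$,
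$$\mathbb E\big[e^{-\beta|\tau|/n^4}\big(f(\Gamma)-\bar f\big)\,\big|\,D=n\big]\longrightarrow0.\tag{11}$$
Along a subsequence on which the normalizing constant of $\mathbb Q$ tends to $0$, this holds trivially.

## 7 Remaining proofs

### 7.1 Fixing the number of faces

**Lemma 12.** *If $N\to\infty$ and $N'/N\to1$, the total variation distance between the laws of $(D,T(x,y))$ under $\mathbb P_N$ and $\mathbb P_{N'}$ tends to $0$.*

*Proof.* Fix a small $\eta>0$ and let $k=\lfloor\eta\sqrt N\rfloor$. In each tree, choose a uniform corner, and let $w$ be its ancestor $k$ generations earlier. This ancestor exists with probability tending to $1$ as $\eta\to0$. Cut off the descendants of $w$.

The number of plane trees with $j$ edges and a marked corner in generation $k$ is
$$4^jp_k(j),\qquad p_k(j):=4^{-j}\,\frac{k+1}{j+1}\binom{2j+2}{j-k}.$$
Under $\mathbb P_N$, a given remaining labeled tree with $i$ edges therefore has probability
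$$\frac{12^{-i}\,p_k(N-i)}{2N\,4^{-N}\mathrm{Cat}_N}.$$
By Stirling's formula, replacing $N$ by $N'$ multiplies this by $1+o(1)$, uniformly for $N-i\ge\varepsilon N$. The values $N-i<\varepsilon N$ have small total probability when $\varepsilon$ is small. So we can couple the two remaining trees, with their depths and weights, to be equal with probability tending to $1$.

Let $R$ bound the depth oscillation in the two removed subtrees. By (F2), $R/N^{1/4}$ is small in probability when $\eta$ is small.

An arc that belongs to only one of the two maps is of one of two kinds. Either it is issued from a removed subtree, or it enters or jumps over that subtree and ends at depth at most $\operatorname{depth}(w)+R$. In the second case it ends on the geodesic issued from the first corner of $w$. In both cases it meets the ball $B(w,2R+2)$ of its map.

By (1), every vertex $v$ on a graph geodesic or a time-optimal path from $y$ to $x$ satisfies $d(y,v)+d(v,x)=D+o(N^{1/4})$. By (F4), such paths avoid the above ball in both maps, with probability tending to $1$ as $\eta\to0$. The two maps then have the same $D$ and the same $T(x,y)$. ∎

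*Proof of the convergence in Theorem 1.* By the Stone–Weierstrass theorem, we may replace the exponential in (11) by any continuous function of $|\tau|/n^4$ vanishing at infinity. The convergence is uniform over compact families of such functions.

Let $\psi_1,\psi_2$ be continuous with compact support in $(0,\infty)$, and put
$$F_N:=\mathbb E_N\big[\psi_2(D/N^{1/4})\big(f(\Gamma)-\bar f\big)\big].$$
Summing over $n$, with $\mathbb P(D=n)\asymp n^{-3}$, gives
$$\sqrt{N_0}\sum_N\mathbb P(|\tau|=N)\,\psi_1(N/N_0)\,F_N\xrightarrow[N_0\to\infty]{}0.$$
By Lemma 12, $F_{N'}-F_N\to0$ whenever $N'/N\to1$. Taking $\psi_1\ge0$ supported close to $1$, we conclude that $F_N\to0$. Together with (F4), this proves the convergence. ∎

### 7.2 Positivity of the variance

Assume that $\omega$ has a bounded density, and suppose for contradiction that $\sigma=0$.

**Step 1. The fluctuation exponent would be small.** Suppose that $(\mathrm H_\chi)$ holds with $\frac1{20}\le\chi\le\frac12+\theta/10$. Iterate (10) over the scales $2^i\ell$ and use $\sigma_{2^i\ell}\to0$. This gives
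$$\sigma_\ell\sqrt{M\ell}\le CM^\nu\varphi(\ell).$$
Proposition 9 then yields $\Phi_{M\ell}(\bar c_\ell)\le CM^{4\delta+\nu}\ell^\chi$ w.o.p. Since $4\delta+\nu<1/40$, the Remark of Section 5.5 gives $(\mathrm H_{\chi'})$ with
$$\chi'=\frac{\chi+\theta/40}{1+\theta}.$$
The fixed point of this map is $1/40$. After finitely many steps, we obtain $(\mathrm H_\chi)$ for some $\chi<1/15$.

We now work under $\mathbb P_N$, conditionally on the map and on $x,y$. Fix a small $\varepsilon>0$. With probability tending to $1$, we have $D\ge N^{1/4-\varepsilon}$ and
$$\operatorname{Var}T(x,y)\le N^{\chi/2+\varepsilon}.\tag{12}$$

**Step 2. The optimal path is confined.** Let $E=N^{\chi/4+\varepsilon}$ and $X=N^\varepsilon$. Let $\pi$ be the time-optimal path from $y$ to $x$, which is a.s. unique. By $(\mathrm H_\chi)$, w.o.p. each vertex $v\in\pi\cap V_t$ satisfies $d(y,v)\le t+E$. A geodesic from $y$ to $v$ then stays at depth at most $t+E/2$. Hence $v^{\downarrow E}\in A_{t+E}(E)$ for $t\le D/2$.

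By Lemma 5, w.o.p. all the sets $A_t(E)$ have at most $XE^2$ elements. By (F1) and (2), w.o.p. the map $v\mapsto v^{\downarrow E}$ is at most $XE^2$-to-one on every level. By (F5), we may assume that all degrees are at most $X$.

So there is a set $\mathcal C$ of at most $Dk$ edges, with $k=X^3E^4$, that does not depend on the weights and has the following property. With conditional probability at least $3/4$, the path $\pi$ uses at least $D/3$ edges of $\mathcal C$.

**Step 3. Confinement forces variance.** We use the method of Newman and Piza [NP95]. Let $F$ be the distribution function of $\omega$, and put $H=F(1-F)$ and $\eta=1/(200k)$.

The expected number of $e\in\mathcal C$ with $H(\omega_e)<\eta$ is at most $4\eta Dk=D/50$. This number is thus at most $D/12$ with probability at least $3/4$. It follows that
$$\sum_{e\in\mathcal C}\mathbb E\big[\mathbf 1_{\{e\in\pi\}}H(\omega_e)\big]\ge D\eta/8.$$

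The function $g_e(u)=\mathbb E[T(x,y)\mid\omega_e=u]$ is nondecreasing and Lipschitz, with $g_e'(u)=\mathbb P(e\in\pi\mid\omega_e=u)$ for almost every $u$. If $\omega'$ is an independent copy of $\omega$, the bound on the density gives
$$\mathbb E|g_e(\omega)-g_e(\omega')|=2\int g_e'(u)H(u)\,du\ge c\,\mathbb E\big[\mathbf 1_{\{e\in\pi\}}H(\omega_e)\big].$$
By orthogonality and the Cauchy–Schwarz inequality,
$$\operatorname{Var}T(x,y)\ge\sum_{e\in\mathcal C}\operatorname{Var}g_e(\omega)\ge c\,\frac{(D\eta)^2}{Dk}\ge c\,\frac D{k^3}\ge N^{1/4-3\chi-C\varepsilon}.$$
Comparing with (12) and letting $\varepsilon\to0$ gives $\chi\ge1/14$. This contradicts $\chi<1/15$. Hence $\sigma>0$, and the proof of Theorem 1 is complete. ∎
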